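\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\newtheorem{TheoremA}{Theorem}
\renewcommand{\theTheoremA}{\Alph{TheoremA}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\def\C{\mathbb C}\def\R{\mathbb R}\def\Z{\mathbb Z}
\def\cB{\mathcal B}\def\cM{\mathcal M}\def\fm{\mathfrak m}
\def\ub{\underline b}\def\es{e_{\#}}\def\id{\mathrm{id}}

\begin{document}
\title{Stably exotic tori in Darboux balls}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Brendel found infinitely many exotic Lagrangian tori in every open subset of a geometrically bounded symplectic manifold of dimension at least six. His tori have special area classes, and a generic small deformation turns them into product tori.

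We remove both restrictions in dimension at least eight. Every small product torus has the classical invariants of infinitely many distinct exotic tori. For almost every area class these can be chosen to remain exotic, and pairwise distinct, under all small deformations. In particular, $\C^n$ contains stably exotic tori for $n\geq4$. The smallest holomorphic disks on these tori have Maslov index zero.
\end{abstract}
\maketitle

\section{Introduction}

Two Lagrangian tori can be Lagrangian isotopic and have the same area and Maslov classes, and still not be related by a symplectomorphism. Brendel \cite{Bre} showed that this happens inside every Darboux ball of dimension at least six. His examples sit on walls in the space of Lagrangians, and the nearby tori off these walls are product tori. We show that from dimension eight on, exotic tori fill open subsets of the space of Lagrangians.

\subsection{Lagrangian tori in symplectic vector spaces}
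Equip $\C^n$ with $\omega=d\lambda$, where $\lambda=\frac12\sum(x_jdy_j-y_jdx_j)$. Let $B(R)=\{\pi|z|^2<R\}$, and let $T(a)=S^1(a_1)\times\dots\times S^1(a_n)$ be the product of circles enclosing the areas $a_j>0$. The areas of its Maslov zero classes form the group
\[
\Gamma(a)=\sum_{i,j}\Z\,(a_i-a_j)\subset\R .
\]
It vanishes exactly when $T(a)$ is monotone. For $n\geq3$ it is dense for all $a$ outside a countable union of planes.

Following \cite{Bre}, two tori in a symplectic manifold $X$ are \emph{distinct} if no symplectomorphism of $X$ maps one to the other. They are \emph{area-equivalent}, written $L\sim L'$, if they are joined by a Lagrangian isotopy which identifies their area classes on $H_2(X,L)$ and $H_2(X,L')$. A torus in $\C^n$ is \emph{exotic} if it is distinct from all product tori.

\begin{definition}
A torus is \emph{stably exotic} if all Lagrangians $C^1$-close to it are exotic. Two tori are \emph{stably distinct} if they have $C^1$-neighbourhoods such that each member of the first is distinct from each member of the second.
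\end{definition}

Exotic tori were discovered by Chekanov \cite{Che96}. Infinite families were found by Auroux \cite{Aur} in $\C^3$ and by Brendel \cite{Bre} in $\C^n$ for $n\geq3$. Each of these tori has a non-zero homology class of Maslov index zero and area zero, so generic area classes do not occur. Brendel and Polterovich asked when exotic tori are unstable, and whether stable examples exist \cite[\S5.1]{Bre}. Hind and Zhang \cite{HZ} found stable examples in certain bounded domains of $\C^2$, which are conjectured to become standard in $\C^2$. We know of no earlier example in a symplectic vector space.

\begin{TheoremA}\label{A}
For $n\geq4$, every non-monotone product torus in $\C^n$ is area-equivalent to infinitely many tori which are stably exotic and pairwise stably distinct.
\end{TheoremA}

\subsection{Lagrangian tori in general symplectic manifolds}
As in \cite{CS}, we allow $X$ to be any open subset of a geometrically bounded symplectic manifold $\widehat X$, and call such $X$ \emph{subtame}. We call a torus in $X$ \emph{standard} if it has property (CS) of \cite{Bre}. This means that it is a product torus in some Darboux chart, subject to the size conditions recalled in \S\ref{s:energy}. As in \cite[Remark 1.20]{Bre}, a torus is \emph{exotic} if it is distinct from all standard tori. In $\C^n$ this is the previous notion.

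The main result of \cite{Bre}, Theorem D there, gives infinitely many distinct, area-equivalent tori in any open subset of a geometrically bounded manifold of dimension at least six. In dimension at least eight we strengthen it in two ways.

\begin{TheoremA}[Local stably exotic tori]\label{B}
Let $X$ be connected and subtame, of dimension $2n\geq8$. Let $\psi\colon B(R)\to X$ be a Darboux chart and $T(a)\subset B(R)$ a product torus with $\Gamma(a)$ dense. Then every non-empty open subset of $X$ contains infinitely many tori which are area-equivalent to $\psi(T(a))$, stably exotic and pairwise stably distinct.
\end{TheoremA}

There is no smallness assumption on $a$ in Theorem \ref{B}. For small $a$, no area class has to be excluded.

\begin{TheoremA}[Every small area class]\label{C}
Let $X$ be subtame of dimension $2n\geq8$ and $\psi\colon B(R)\to X$ a Darboux chart. There is $\varepsilon>0$ such that, for every $a\in(0,\varepsilon)^n$, the image of $\psi$ contains infinitely many pairwise distinct exotic tori area-equivalent to $\psi(T(a))$. If $T(a)$ is not monotone, at least one of them can be chosen stably exotic, and all of them if $n\geq6$.
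\end{TheoremA}

When $\Gamma(a)$ is discrete, the proof of Theorem \ref{C} also uses Brendel's tori. The next statement is obtained in \cite[\S2.4]{Bre}, without stability, for monotone toric manifolds satisfying a condition on displacement energies.

\begin{corollary}\label{toric}
Every compact toric manifold of dimension at least eight contains infinitely many area-equivalent, pairwise stably distinct tori, all of whose small deformations are distinct from all toric fibres.
\end{corollary}

Our results do not cover dimension six, and we obtain no monotone stably exotic tori; see Section \ref{s:q}.

\subsection{Key ideas: construction}
The Harvey--Lawson cone in $\C^3$ has a smoothing by a solid torus, whose core bounds a holomorphic disk of Maslov index zero and arbitrarily small area \cite{HL,Joy}. We use the $h$-principle to complete the cone to an immersed singular three-torus. One more complex direction removes the double points, as in the construction of Audin--Lalonde--Polterovich \cite{ALP}. We then smooth the cone point and multiply by circles. For earlier uses of such singularities and their smoothings, see \cite{Han,HP}.

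\subsection{The invariant}
Let $\|H\|=\int_0^1(\max H_t-\min H_t)\,dt$ be the Hofer norm of a compactly supported Hamiltonian on $X$, and $\phi_H$ its time-one map. The displacement energy $e(L)$ is the infimum of $\|H\|$ over all $H$ with $\phi_H(L)\cap L=\varnothing$.

\begin{definition}
The \emph{intersection energy} of a Lagrangian $n$-torus is
\[
\es(L)=\inf\bigl\{\|H\| \bigm| \phi_H(L)\pitchfork L,\ \#(\phi_H(L)\cap L)<2^n\bigr\}.
\]
\end{definition}

Both $e$ and $\es$ are invariant under symplectomorphisms of $X$. Let $\hbar(L)$ be Chekanov's minimal area of holomorphic curves, see \S\ref{s:energy}. His theorem \cite{Che98} gives $\hbar\leq\es\leq e$, and for standard tori all three numbers agree.

\subsection{Key ideas: distinguishing tori}
On our tori, the Maslov zero disk lets us cancel a quarter of the intersection points at a cost equal to its area. Displacement costs strictly more. For $b\in\R^n$ write $\ub=\min\{b_4,\dots,b_n\}$.

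\begin{proposition}\label{main}
Let $X$ be subtame of dimension $2n\geq8$ and $\psi\colon B(R)\to X$ a Darboux chart. There are $\varepsilon>0$ and a smooth family of Lagrangian embeddings $T^n\to B(R)$, with images $L_b$, indexed by the open set
\[
\cB=\{b\in(-\varepsilon,\varepsilon)^n\mid 0<b_1<\ub\},
\]
with the following properties.
\begin{enumerate}
\item The standard basis of $H_1(T^n)$ has areas $b_1,\dots,b_n$ on $L_b$. Some Lagrangian isotopy in $\C^n$ takes $L_b$ to a product torus, and this basis to one with Maslov indices $0,0,2,\dots,2$.
\item $\hbar(\psi(L_b))=\es(\psi(L_b))=b_1$.
\item $\min\{2b_1,\ub\}\leq e(\psi(L_b))\leq\ub$.
\end{enumerate}
\end{proposition}

Thus $\es<e$ on the whole family. Since the family has $n$ parameters, it contains all small deformations of its members up to Hamiltonian isotopy.

\begin{remark}
Keren Yaar \cite{KY} asks which symplectic manifolds contain a closed Lagrangian with $\hbar<e<\infty$. By Proposition \ref{main}, all geometrically bounded manifolds of dimension at least eight do.
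\end{remark}

\subsection{Structure of the paper}
Section \ref{s:b} states the results we quote. In Section \ref{s:c} we construct the tori, prove Proposition \ref{main} and deduce the theorems. Section \ref{s:q} lists what remains open.

\section{Background}\label{s:b}

\subsection{Displacement energy and holomorphic curves}\label{s:energy}
We consider tame almost complex structures $J$ for which $\widehat X$ is geometrically bounded. This property survives changes of $J$ on a compact set. Let $\lambda_S(J)>0$ be the infimum of the areas of non-constant $J$-spheres in $\widehat X$. Let $\lambda_D(L,J)$ be the same quantity for $J$-disks with boundary on $L$. Set $\hbar(L)=\sup_J\min\{\lambda_S(J),\lambda_D(L,J)\}$.

\begin{theorem}[Chekanov \cite{Che98}]\label{chek}
If $\|H\|<\hbar(L)$ and $\phi_H(L)$ is transverse to the closed Lagrangian $L$, then $\#(\phi_H(L)\cap L)\geq\dim H_*(L;\Z/2)$.
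\end{theorem}

Hamiltonians on $X$ extend by zero to $\widehat X$, so $\hbar\leq\es\leq e$ for tori in $X$.

A torus is standard if it equals $\psi(T(a))$ for a chart $\psi\colon B(R)\to X$ with $\sum a_j+\min a<R$, and $\min a<\lambda_S(J)$ for some $J$ which is standard in the chart. These conditions are open in $a$. They hold for all small $a$ in a given chart, after shrinking the chart. For such a torus, \cite[Proposition 2.1]{CS} and the proof of \cite[Proposition 1.14]{Bre} give $\hbar\geq\min a$, and give displacements inside the chart with energy arbitrarily close to $\min a$. Hence
\begin{equation}\label{std}
\hbar=\es=e=\min a\qquad\text{for standard tori.}
\end{equation}

We use the monotonicity lemma \cite[\S\S4.3, 4.7]{Sik} in the following form. Let $Q$ be a compact subset of a symplectic manifold with a tame $J$. Let $\Lambda$ be a Lagrangian submanifold, possibly empty, which is closed in a neighbourhood $V$ of $Q$. Then there is $c>0$ such that every non-constant $J$-disk which meets $Q$, and whose boundary points in $V$ lie on $\Lambda$, has area at least $c$. The same $c$ works for all $C^\infty$-small perturbations of $\Lambda$.

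\subsection{Lagrangian immersions and isotopies}
A \emph{Lagrangian frame} is a real basis of a Lagrangian subspace of $\C^m$. The space of these frames lies in $\mathrm{GL}(m;\C)$, and both spaces deformation retract to $U(m)$. The differential of a Lagrangian immersion of a domain in $T^m$ is a field of Lagrangian frames.

\begin{theorem}[Gromov--Lees, see {\cite[Chapter 16]{EM}}]\label{GL}\leavevmode
\begin{enumerate}
\item Two Lagrangian immersions $T^m\to\C^m$ with homotopic differentials are homotopic through Lagrangian immersions.
\item Let $W\subset T^m$ be a compact domain and $A\subset W$ a closed subset. Let $j$ be an immersion into $\C^m$, defined near $A$, with $j^*\lambda=0$. If $dj$ extends to a field $g$ of Lagrangian frames on $W$, then $j|_A$ extends to an exact Lagrangian immersion of $W$ whose differential is homotopic to $g$ relative to $A$.
\end{enumerate}
\end{theorem}

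The following is \cite[Proposition 5.1(a)]{Che96}; see also \cite[\S1.4]{BCL}.

\begin{theorem}[Chekanov]\label{mon}
Every automorphism of $H_1(T(a))$ preserving the Maslov class is induced by a loop of Lagrangian tori in $\C^n$.
\end{theorem}

Any Lagrangian isotopy in $\C^n$ with endpoints in $B(R)$ can be moved into $B(R)$ by scaling. If it preserves the periods of $\lambda$ from one end to the other, then it has zero flux. Its image under a Darboux chart is then an area-equivalence.

\subsection{Versal deformations and lifted Vianna tori}\label{s:vd}
By Weinstein's theorem, a Lagrangian $C^1$-close to $L$ is determined up to Hamiltonian isotopy by its flux $c\in H^1(L;\R)$. A family parametrized by $c$ is called a \emph{versal deformation}. The germ of $e$ along it is an invariant of $L$ up to $\mathrm{GL}(n;\Z)$, see \cite{Che96} and \cite[\S2.4]{Bre}.

The \emph{index} of two independent integer vectors is the index of their span in its saturation. The next result is needed only for Theorem \ref{C}.

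\begin{theorem}[Brendel {\cite[\S\S4.5--4.7]{Bre}}]\label{bre}
Let $k\geq3$ and $x=(s,s,s,x_4,\dots,x_k)$ with $0<s\leq x_j$. For each of the infinitely many Markov triples $\fm$ there is a torus $N_\fm\sim T(x)$ in $\C^k$ with the following property. For $c$ in an open dense subset of a neighbourhood of $0$, its versal deformation is Hamiltonian isotopic to a product torus $T(x(c))$, with $x(c)$ close to $x$ and
\[
\min x(c)=s+\min_{v\in V_\fm}\langle c,v\rangle .
\]
Here $V_\fm\subset\Z^k$ is a finite set of linearly independent vectors. Three pairs in $V_\fm$ have the entries of $\fm$ as indices, and all other pairs have index one. All isotopies can be taken in any ball $B(R')$ with $R'>\sum x_j$.
\end{theorem}

\section{Constructions and proofs}\label{s:c}

\subsection{A singular torus}
Let $\theta_1,\theta_2,\theta_3$ be the coordinates on $T^3=(\R/2\pi\Z)^3$, and set
\[
u=\bigl(\sin^2(\theta_2/2)+\sin^2(\theta_3/2)\bigr)^{1/2}.
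\]
The set $\{u<1\}$ is a solid torus with coordinates $\theta_1$ and $w=\sin(\theta_2/2)+i\sin(\theta_3/2)$, where $|\theta_2|,|\theta_3|<\pi$. On it $u=|w|$. For $\delta\geq0$ define
\begin{equation}\label{HL}
j_\delta(\theta_1,w)=\Bigl(\sqrt{\delta/\pi+|w|^2}\;e^{i\theta_1},\ w,\ \bar w\,e^{-i\theta_1}\Bigr)\in\C^3 .
\end{equation}
A direct computation gives $j_\delta^*\lambda=\frac{\delta}{2\pi}d\theta_1$. So $j_\delta$ is a Lagrangian embedding for $\delta>0$. The map $j_0$ collapses the core $\{u=0\}$ and embeds its complement; its image is part of the Harvey--Lawson cone.

Choose a continuous $\varsigma\colon[0,1)\to[0,1]$ with $\varsigma(0)=1$ and support in $[0,\frac14)$. At $\theta\in\{u\leq\frac23\}$, let $g(\theta)$ be the differential of $j_\delta$ for the value $\delta=\varsigma(u(\theta))$. This is a field of Lagrangian frames. Its determinant is constant along the core, so it is null-homotopic. The field
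\[
g_0=\operatorname{diag}(1,1,e^{i\theta_3})
\]
is also null-homotopic on this solid torus. Hence $g$ extends to a field on $T^3$ homotopic to $g_0$. Apply Theorem \ref{GL}(2) with $W=\{u\geq\frac14\}$ and $A=\{\frac14\leq u\leq\frac12\}$. We obtain a map $\kappa\colon T^3\to\C^3$ such that:
\begin{itemize}
\item[(K1)] $\kappa=j_0$ on $\{u\leq\frac12\}$;
\item[(K2)] $\kappa$ is an exact Lagrangian immersion on $\{u>0\}$;
\item[(K3)] the field equal to $g$ on $\{u\leq\frac12\}$ and to $d\kappa$ elsewhere is homotopic to $g_0$.
\end{itemize}
By convexity, (K3) then holds for every choice of $\varsigma$.

Let $K$ be $T^3$ with the core collapsed to a point $o$. The induced map $\kappa\colon K\to\C^3$ is locally injective. It therefore extends to a local diffeomorphism $\iota\colon M\to\C^3$ of a manifold $M\supset K$, as follows. Fix a metric on $K$ and $\rho>0$ such that $\kappa$ is injective on sets of diameter at most $2\rho$. Choose $\eta>0$ such that $|\kappa(p)-\kappa(q)|\geq2\eta$ whenever $\rho\leq d(p,q)\leq2\rho$. Let $M$ be the set of pairs $(p,z)\in K\times\C^3$ with $|z-\kappa(p)|<\eta$, where $(p,z)$ and $(q,z)$ are identified if $d(p,q)<\rho$. This is an equivalence relation by the choice of $\eta$. The quotient is a Hausdorff manifold, with $\iota[p,z]=z$, and $K$ embeds by $p\mapsto[p,\kappa(p)]$.

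We give $M$ the symplectic form and the complex structure pulled back by $\iota$. Near $o$, the pair $(M,K)$ is a ball in $\C^3$ containing the cone.

\begin{lemma}\label{gp}
Let $Y$ be a symplectic $8$-manifold and $Z\subset Y$ a compact set which is a finite union of submanifolds of dimension at most three. Let $G_t\colon Y\to\C^4$, $t\in[0,1]$, be a smooth family of symplectic immersions. Then there is an arbitrarily small, compactly supported Hamiltonian isotopy of $Y$ whose time-one map $\Phi$ makes every $G_t\circ\Phi$ injective on $Z$.
\end{lemma}

\begin{proof}
By compactness there is $\rho>0$ such that $G_t\Phi(p)\neq G_t\Phi(q)$ for all $p,q\in Z$ with $0<d(p,q)\leq\rho$, all $t$, and all $\Phi$ close to the identity. Choose Hamiltonians $H_1,\dots,H_N$ whose vector fields span $T_pY\oplus T_qY$ for all $p,q\in Z$ with $d(p,q)\geq\rho$. Let $\Phi_s$ be the time-one map of $\sum s_iH_i$. For small $s$ and such pairs, the map
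\[
(s,t,p,q)\mapsto G_t\Phi_s(p)-G_t\Phi_s(q)\in\C^4
\]
is a submersion in $s$. Its zero set has dimension at most $N+1+6-8<N$, so its projection misses almost every small $s$.
\end{proof}

Apply the lemma to $Z=K\times\{0\}\subset M\times\C$ and the constant family $\iota\times\id$. The map $G=(\iota\times\id)\circ\Phi$ is an embedding near $Z$. Replace $M$ by a smaller neighbourhood of $K$ and choose a small disk $D\subset\C$ about $0$. Then $G$ embeds a neighbourhood of the compact closure of $M\times D$. Moreover, $G$ is joined to $\iota\times\id$ through symplectic immersions, and $G^*\lambda-(\iota\times\id)^*\lambda$ is exact.

Set $P=M\times D^{n-3}$, embedded in $\C^n$ by $G\times\id$. Proposition \ref{main} is unaffected by rescaling $\omega$. So we may assume that $B(R)$ contains the closure of $P$, and we regard $P$ as a subset of $X$.

\subsection{The tori and their isotopy class}\label{s:tori}
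Choose $0<r<\frac1{20}$ so small that the Euclidean ball of radius $9r$ about $o$ is defined in $M$ and meets $K$ only in the cone. Let $B\subset M$ be the ball of radius $8r$. Since $|j_0|=\sqrt3\,u$, we have $K\cap\overline B\subset\{u<5r\}$.

On a neighbourhood of $\{u\geq r\}\subset K$ in $M$, choose closed one-forms $\sigma_1,\sigma_2,\sigma_3$ whose restrictions have the classes $[d\theta_i]/2\pi$. After adding exact forms, we may assume that
\[
\sigma_1=\tfrac1{2\pi}\,d\arg z_1,\qquad \sigma_2=\sigma_3=0\qquad\text{near }\{r\leq u\leq5r\}.
\]
For small $b$, let $\varphi_b$ be the time-one map of the symplectic vector field $\xi$ with $\omega(\xi,\cdot)=\sum_{i\leq3}b_i\sigma_i$. Near $\{r\leq u\leq5r\}$ it adds $b_1$ to $\pi|z_1|^2$ and fixes $\arg z_1$, $z_2$ and $z_3$. For $b_1>0$ we can therefore define
\[
\kappa_b\colon T^3\to M,\qquad
\kappa_b=\begin{cases}j_{b_1}&\text{on }\{u\leq5r\},\\ \varphi_b|_K&\text{on }\{u\geq r\}.\end{cases}
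\]
For small $b$ this is a Lagrangian embedding. Indeed, each of the two pieces is embedded, and $\{u\leq r\}$ and $\{u\geq5r\}$ have disjoint images. The image $K_b$ satisfies
\begin{equation}\label{inB}
K_b\cap B\subset j_{b_1}(\{u\leq5r\}).
\end{equation}
Define
\[
L_b=K_b\times S^1(b_4)\times\dots\times S^1(b_n)\subset P .
\]
Below we decrease $\varepsilon$ finitely many times.

\begin{proof}[Proof of Proposition \ref{main}(1)]
The three basic loops of $T^3$ can be drawn in $\{u\geq r\}$. By (K2) and the definition of $\varphi_b$, the periods of $\iota^*\lambda$ on them are $b_1,b_2,b_3$. The embedding $G$ does not change periods. This proves the claim on areas.

Next, $d(\iota\kappa_b)$ is homotopic to $g_0$. To see this, take $\varsigma$ supported in $[0,r)$. For $t\in[0,1]$, use the differential of $j_\delta$ with $\delta=(1-t)b_1+t\varsigma(u)$ on $\{u\leq r\}$, and the differential of $\iota\circ\varphi_{(1-t)b}$ on $\{u\geq r\}$. This homotopy ends at the field in (K3).

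The torus $T(1,1,1)$ has the parametrization
\[
p(\theta)=\pi^{-1/2}\bigl(e^{i\theta_1},e^{i\theta_2},e^{i(\theta_3-\theta_1-\theta_2)}\bigr),
\]
whose basic loops have Maslov indices $0,0,2$. Its differential is a diagonal matrix of these three phases times a constant matrix. The three diagonal circles are conjugate in the connected group $U(3)$, so $dp$ is homotopic to $g_0$. By Theorem \ref{GL}(1), $\iota\kappa_b$ and $p$ are joined through Lagrangian immersions.

Extend $\kappa_b$ to a Weinstein chart $\chi$. First deform $G$ to $\iota\times\id$, and then extend the regular homotopy to Weinstein neighbourhoods. This gives a path of symplectic immersions $G_t$ into $\C^4$, defined near $Z=T^3\times\{0\}$ in $T^*T^3\times\C$. It starts at $G\circ(\chi\times\id)$ and ends at $\chi'\times\id$, where $\chi'$ is a Weinstein chart extending $p$. Both ends are embeddings near $Z$.

Let $\Phi_\tau$, $\tau\in[0,1]$, be the small isotopy of Lemma \ref{gp}. Concatenate the paths $G_0\Phi_\tau$, $G_t\Phi_1$ and $G_1\Phi_{1-\tau}$. All these maps are injective on $Z$, hence on a common neighbourhood of $Z$. For small $\rho$, restricting them to $T^3\times S^1(\rho)$ gives a Lagrangian isotopy from $G(K_b\times S^1(\rho))$ to $T(1,1,1,\rho)$. Precede it by shrinking $S^1(b_4)$ to $S^1(\rho)$, and multiply by the remaining circles.
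\end{proof}

\subsection{Small holomorphic disks}
Fix $J$ on $\widehat X$, independent of $b$, which equals the product complex structure on $P$. Set $m(b)=\min\{2b_1,\ub\}$, and note that $m(b)>b_1$.

\begin{lemma}\label{disks}
For small $\varepsilon$ and $b\in\cB$, no non-constant $J$-sphere has area less than $m(b)$. Up to reparametrization, the non-constant $J$-disks on $L_b$ of area less than $m(b)$ are
\[
D_q(z)=\bigl(\sqrt{b_1/\pi}\,z,\,0,\,0;\,q\bigr),\qquad q\in T(b_4,\dots,b_n).
\]
They have area $b_1$ and Maslov index zero, and they are regular.
\end{lemma}

\begin{proof}
The claim on spheres holds once $2\varepsilon<\lambda_S(J)$.

Fix a compact neighbourhood $P'=M'\times(D')^{n-3}$ of $K\times\{0\}$ in $P$. For small $\varepsilon$, all $L_b$ stay a definite distance from $\partial P'$. By monotonicity, a disk leaving $P'$ has area at least a constant independent of $b$. So for small $\varepsilon$, a disk of area less than $m(b)$ lies in $P'$, and has holomorphic components $(v,v_4,\dots,v_n)$. The area of $v_j$ is a non-negative integer multiple of $b_j$, so $v_j$ is constant.

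Near the compact set $M'\setminus B$, the torus $K_b$ is a $C^\infty$-small perturbation of the smooth part of $K$. Monotonicity again shows that, for small $\varepsilon$, the disk $v$ lies in $B$. By \eqref{inB} its boundary lies on the image of $j_{b_1}$.

Write $v=(z_1,z_2,z_3)$. Its area is $b_1$ times the winding number of $z_1$ on the boundary, so this winding number is one. By \eqref{HL}, the holomorphic function $z_1z_2z_3$ is real on the boundary, hence constant. Since $z_1$ has a zero, the constant is zero. Thus $w=0$ along the boundary, and $z_2\equiv z_3\equiv0$. It follows that $z_1$ is $\sqrt{b_1/\pi}$ times an automorphism of the disk.

The linearized problem at $D_q$ splits. It has rank-one summands of Maslov indices $2,0,\dots,0$, which are surjective. The remaining summand has rank two and boundary condition $\xi_3=\bar z\,\bar\xi_2$. Its Maslov index is $-2$, so its Fredholm index is zero. For an element of its kernel, the holomorphic functions $z\xi_3$ and $\xi_2$ are conjugate on the boundary. They are therefore constant, and evaluating at $z=0$ shows that both vanish. So this summand is surjective too.
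\end{proof}

In particular, $\hbar(L_b)\geq b_1$. The boundaries of the disks $D_q$ cover the codimension two subtorus
\[
Z_b=\kappa_b(\{u=0\})\times T(b_4,\dots,b_n)\subset L_b
\]
exactly once.

\subsection{Cancelling intersection points}
\begin{proof}[Proof of Proposition \ref{main}(2)]
By Theorem \ref{chek} and Lemma \ref{disks}, it suffices to prove $\es(L_b)\leq b_1$.

The function $u\sin\theta_1$ on $K\setminus\{o\}$ has exactly six critical points, all non-degenerate. They are given by $\theta_1=\pm\pi/2$ and $(\theta_2,\theta_3)\in\{(\pi,0),(0,\pi),(\pi,\pi)\}$, and the critical values have modulus at least one. On the cone this function equals $\operatorname{Im}z_1$. So there is a bounded smooth function $F$ on $M$ with
\[
F=\operatorname{Im}z_1\ \text{ on }B,\qquad F|_K=u\sin\theta_1 .
\]
Let $f^\tau$ be its Hamiltonian flow. In $B$ it translates $\operatorname{Re}z_1$ at unit speed.

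We claim that there is $\tau_0\in(0,r)$ such that the following holds for all small $b$ and $0<\tau\leq\tau_0$.
\begin{itemize}
\item[$(*)$] The points $x\in\kappa_b(\{u\geq2r\})$ with $f^\tau(x)\in K_b$ are one point near each of the six critical points, and the intersection is transverse there.
\end{itemize}
Indeed, near a point of $\{u\geq2r\}\subset K$, take Darboux coordinates depending smoothly on $b$ in which $K_b=\{y=0\}$. The function $y(f^\tau(x))/\tau$ of $x\in K_b$ extends smoothly to $\tau=0$, where it equals $\pm d(F|_{K_b})$. The claim follows from compactness and the implicit function theorem at $(\tau,b)=(0,0)$.

Put $\varrho=\sqrt{b_1/\pi}$, and assume $3\varrho<\tau_0$. Given $\eta>0$, choose a smooth $h\colon\R\to\R$ such that
\begin{itemize}
\item $0<h'\leq3\varrho$, and $h'$ is constant on $\{|y|\geq2\varrho\}$;
\item $h'(y)>2\sqrt{\varrho^2-y^2}$ for $|y|\leq\varrho$;
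\item $h$ maps the range of $F$ into $[0,b_1+\eta]$.
\end{itemize}
This is possible because $\int_{-\varrho}^{\varrho}2\sqrt{\varrho^2-y^2}\,dy=b_1$. The time-one map of $h\circ F$ is
\[
\phi(x)=f^{h'(F(x))}(x).
\]
We count the points $x\in K_b$ with $\phi(x)\in K_b$.

Suppose first that $x\in\kappa_b(\{u\geq2r\})$. By $(*)$, $x$ is close to one of the six critical points. There $h'\circ F$ is constant, so we get exactly six transverse intersection points.

Suppose next that $x=j_{b_1}(\theta_1,w)$ with $|w|\leq2r$. Then $\phi(x)$ lies in $B$, and differs from $x$ by a real translation of $z_1$ of length $h'(\operatorname{Im}z_1)>0$. By \eqref{inB}, $\phi(x)=j_{b_1}(\theta_1',w')$ for some $(\theta_1',w')$. Comparing second coordinates gives $w'=w$. If $w\neq0$, comparing third coordinates gives $\theta_1'=\theta_1$, and so $\phi(x)=x$, which is false. If $w=0$, the translation joins two points of the circle $|z_1|=\varrho$ at the same height $y$. Its length is then $2\sqrt{\varrho^2-y^2}<h'(y)$, which is again false. So there are no further intersection points.

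On each factor $D$, choose a non-negative Hamiltonian, at most $\eta$, which moves $S^1(b_j)$ to a circle meeting it transversally in two points. Add these to $h\circ F$. Multiply the sum by a cut-off function with values in $[0,1]$, supported in $P$ and equal to one near the trace of $L_b$. The resulting Hamiltonian has norm at most $b_1+(n-2)\eta$. It produces $6\cdot2^{n-3}<2^n$ transverse intersection points. Now let $\eta\to0$.
\end{proof}

\subsection{The displacement energy}
We use the moduli spaces from Oh's proof \cite{Oh} of Chekanov's bound, allowing one disk to bubble off. The idea that Maslov zero disks cannot account for the displacement of a torus comes from Fukaya \cite{Fuk}. In our energy range no multiple covers appear, so classical transversality suffices.

\begin{proof}[Proof of Proposition \ref{main}(3)]
For small $\varepsilon$, the circle $S^1(b_j)$ can be displaced inside $D$ with energy arbitrarily close to $b_j$. Cutting off in the other factors gives $e(L_b)\leq\ub$.

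For the lower bound, write $L=L_b$ and $Z=Z_b$. Suppose that $H$ displaces $L$ and that $\max\{\|H\|,b_1\}<E<m(b)$.

\emph{Step 1: the moduli spaces.} Let $\Delta$ be the closed unit disk, and identify $\Delta\setminus\{\pm1\}$ with $\R\times[0,1]$. Choose a smooth family of compactly supported functions $\chi_\rho\colon\R\to[0,1]$, $\rho\geq0$, non-decreasing for $s<0$ and non-increasing for $s>0$. We require $\chi_\rho=0$ for $\rho$ near $0$, and $\chi_\rho=1$ on $[-\rho,\rho]$ for $\rho\geq1$. Consider maps $v\colon(\Delta,\partial\Delta)\to(\widehat X,L)$ solving
\[
\partial_sv+J\bigl(\partial_tv-\chi_\rho(s)X_{H_t}(v)\bigr)=0 .
\]
The energy of a solution is at most $\omega(v)+\|H\|$. For large $\rho$ there is no solution with $\omega(v)\leq0$. Otherwise, slices $v(s,\cdot)$ of small energy would converge to a Hamiltonian chord from $L$ to $L$.

Add a small generic Hamiltonian perturbation, supported in the interior of $\Delta$ and in a compact subinterval of $\{\rho>0\}$. As usual \cite[Chapter 8]{MS}, this makes the parametrized solution spaces regular, and makes evaluation at distinct boundary points transverse to given submanifolds. Near $\rho=0$ no perturbation is needed, since the solutions with $\omega(v)\leq0$ are constant and regular. The parameter $\rho$ stays bounded, and every solution satisfies
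\begin{equation}\label{en}
\omega(v)>-E>-2b_1 .
\end{equation}

Fix $p\in L\setminus Z$. For $k=0,1$, let $\cM_k$ be the space of pairs $(\rho,v)$, where $v$ is a solution of Maslov index zero with $\omega(v)=-kb_1$ and $v(1)=p$. Both spaces are one-dimensional manifolds. The boundary of $\cM_0$ is the constant map at $\rho=0$, and $\cM_1$ has no boundary. We arrange that
\[
\operatorname{ev}\colon\cM_1\times\partial\Delta\to L,\qquad(\rho,v,z)\mapsto v(z),
\]
is transverse to $Z$.

\emph{Step 2: compactness and gluing.} Gromov compactness applies, because $\widehat X$ is geometrically bounded. Apply \eqref{en} to the main component of a limit of elements of $\cM_k$. It shows that the bubbles have total area less than $E-kb_1$. By Lemma \ref{disks}, there is no bubbling for $k=1$, so $\cM_1$ is a finite union of circles.

For $k=0$ there is at most one bubble, and it is a disk $D_q$. It cannot form at the point $1$, since $p\notin Z$. So a nodal limit consists of $(\rho,v)\in\cM_1$ and a point $z\in\partial\Delta$ with $v(z)\in Z$, where the unique disk $D_q$ through $v(z)$ is attached.

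Conversely, consider such a configuration. Both components are regular, and their evaluation maps at the node are transverse. Under these hypotheses, the gluing theorem for one boundary node says that the configuration is the limit of exactly one end of $\cM_0$; see \cite[\S4]{BC} or \cite[Chapter 7]{FOOO}. Counting the ends and boundary points of $\cM_0$ gives
\begin{equation}\label{odd}
\#\operatorname{ev}^{-1}(Z)\equiv1\pmod2 .
\end{equation}

\emph{Step 3: the count is even.} The Poincar\'e dual of $Z$ is a product $\zeta\cup\zeta'$ of two classes in $H^1(L;\Z)$. Let $S$ be a component of $\cM_1$. The map $\operatorname{ev}$ is constant on $S\times\{1\}$. So on the torus $S\times\partial\Delta$, both $\operatorname{ev}^*\zeta$ and $\operatorname{ev}^*\zeta'$ are multiples of the generator of $H^1(\partial\Delta)$, and their product vanishes. Hence $\#\operatorname{ev}^{-1}(Z)$ is even, contradicting \eqref{odd}.
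\end{proof}

\subsection{Proofs of Theorems \ref{A} and \ref{B}}\label{s:AB}
By Proposition \ref{main}(1), the family $L_b$ is a versal deformation of each of its members. By (2) and (3), it satisfies $\es=b_1<e$ throughout. Together with \eqref{std}, this proves:
\begin{equation}\label{stable}
\begin{gathered}
\text{every $\psi(L_b)$ is stably exotic, and}\\
\text{$\psi(L_b)$ and $\psi(L_{b'})$ are stably distinct if $b_1\neq b_1'$.}
\end{gathered}
\end{equation}
It remains to match area classes.

\begin{lemma}\label{arith}
Let $T(a)\subset B(R)$.
\begin{enumerate}
\item If $H_1(T(a))$ has a basis with Maslov indices $0,0,2,\dots,2$ and areas $b\in\cB$, then $\psi(L_b)\sim\psi(T(a))$.
\item Let $\alpha$ be a primitive class of Maslov index zero and area $\delta>0$. Then there is a basis with these Maslov indices and with areas $b_1=\delta$, $b_2,b_3\in[0,\delta)$ and $b_4,\dots,b_n\in[2\delta,3\delta)$.
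\end{enumerate}
\end{lemma}

\begin{proof}
(1) Continue the isotopy of Proposition \ref{main}(1) through product tori to $T(a)$. By Theorem \ref{mon}, after appending a loop it takes the standard basis to the given one. The periods of $\lambda$ at the two ends then agree. Scale the isotopy into $B(R)$.

(2) Complete $\alpha$ to a basis $\alpha,g_2,\dots,g_{n-1}$ of the Maslov zero classes, and let $\beta$ have Maslov index two. Then $\alpha,\,g_2,\,\beta,\,\beta+g_3,\dots,\beta+g_{n-1}$ is a basis. Add suitable multiples of $\alpha$ to all its members but the first.
\end{proof}

\begin{proof}[Proof of Theorem \ref{B}]
Let $U$ be the open set. Choose a compactly supported Hamiltonian diffeomorphism moving $\psi(0)$ into $U$. It moves $\psi(B(R'))$ into $U$ for some $R'\leq R$. Apply Proposition \ref{main} to $\psi|_{B(R')}$.

Since $\Gamma(a)$ is dense, there are Maslov zero classes of arbitrarily small positive area. Dividing by their divisibility makes them primitive. So there are primitive Maslov zero classes with areas $\varepsilon/3>\delta_1>\delta_2>\dots>0$. For each $i$, Lemma \ref{arith} gives a torus $\psi(L_b)\sim\psi(T(a))$ in $\psi(B(R'))$ with $b_1=\delta_i$. Move these tori into $U$ and apply \eqref{stable}.
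\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
Primitive Maslov zero classes of $T(a)$ have infinitely many positive areas. We have just seen this when $\Gamma(a)$ is dense. Otherwise $\Gamma(a)=\gamma\Z$ with $\gamma>0$. The Maslov zero classes then have a basis $g,h_1,\dots,h_{n-2}$ with areas $\gamma,0,\dots,0$, and $kg+h_1$ is primitive of area $k\gamma$.

Given such an area $\delta$, choose $b$ by Lemma \ref{arith}(2). Apply Proposition \ref{main} to a ball in $X=\C^n$, and choose $t>0$ so small that $tb\in\cB$ and $T(ta)$ lies in the ball. The dilated torus $t^{-1/2}L_{tb}$ is area-equivalent to $T(a)$. It is stably exotic, and $\es$ is continuous near it with value $\delta$. Different values of $\delta$ therefore give stably distinct tori.
\end{proof}

\subsection{Proof of Theorem \ref{C}}
If $\Gamma(a)$ is dense, apply Theorem \ref{B} to the component of $X$ containing the chart. Its proof uses only the invariants $\es$ and $e$, so the tori are also distinct in $X$. Otherwise $\Gamma(a)=\gamma\Z$ with $0\leq\gamma<\varepsilon$. Choose a basis $g,h_1,\dots,h_{n-2}$ of the Maslov zero classes with areas $\gamma,0,\dots,0$.

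Let $\beta$ be the class of $S^1(a_1)$. The Maslov two classes
\[
\beta,\ \beta+h_1,\ \beta+h_2,\ \beta+g,\ \beta+h_3,\ \dots,\ \beta+h_{n-2}
\]
form a basis. By Theorem \ref{mon}, $T(a)\sim T(x)$ for $x=(a_1,a_1,a_1,a_1+\gamma,a_1,\dots,a_1)$. Take the tori $N_\fm\sim T(x)$ of Theorem \ref{bre}. For small $\varepsilon$, the tori $\psi(T(x(c)))$ are standard. By \eqref{std}, the germ of $e$ at $\psi(N_\fm)$ equals $a_1+\min_{v\in V_\fm}\langle c,v\rangle$ on an open dense set. The indices of pairs in $V_\fm$ then distinguish these tori. For a standard torus all such indices are one, so $\psi(N_\fm)$ is exotic for $\fm\neq(1,1,1)$. This part of the argument is Brendel's.

If $\gamma>0$ and $\varepsilon$ is small, Lemma \ref{arith} with $\alpha=g$ gives a stably exotic torus in the same class. It is distinct from every $\psi(N_\fm)$, since those have standard tori arbitrarily close to them.

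Finally let $\gamma>0$ and $n\geq6$. Choose a Maslov two class $\beta'$ of area $s\in(2\gamma,4\gamma)$. The basis
\[
2g+h_1,\ g,\ \beta',\ \beta'+h_2,\ \dots,\ \beta'+h_{n-2}
\]
has areas $b=(2\gamma,\gamma,s,\dots,s)$, and $b\in\cB$ for small $\varepsilon$. Take $N_\fm\sim T(s,\dots,s)$ in $D^{n-3}$, from Theorem \ref{bre} with $k=n-3$. Then $K_b\times N_\fm\sim L_b\sim\psi(T(a))$ in $X$.

On an open dense set, the versal deformation of $K_b\times N_\fm$ is Hamiltonian isotopic to tori $L_{b'}$, with $b'$ close to $b$ and $(b'_4,\dots,b'_n)=x(c)$. These are exotic. Being equivalent to a standard torus is an open condition, so $K_b\times N_\fm$ is stably exotic. Since $b_1'<\underline{b}'<2b_1'$, Proposition \ref{main}(3) gives $e(L_{b'})=\min x(c)$. So the germ of $e$ again determines $\fm$. \qed

\subsection{Proof of Corollary \ref{toric}}
Let $T_x$ be the fibre over an interior point $x$ of the moment polytope. Let $d(x)$ be the integral affine distance from $x$ to the boundary. For the toric complex structure, every non-constant disk on $T_x$ has area at least $d(x)$, see \cite{CO}. Choose $d_0>0$ smaller than the area of every non-constant holomorphic sphere. Then $\hbar(T_x)\geq\min\{d(x),d_0\}$.

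Near a boundary point of the polytope, the toric manifold is modelled on $\C^k\times T^*T^{n-k}$. A fibre close enough to that point can be displaced in this model, by displacing its smallest circle in $\C^k$, with energy arbitrarily close to $d(x)$. The boundary is compact. So after decreasing $d_0$ we have $e(T_x)\leq d(x)$ whenever $d(x)<d_0$.

Hence every fibre with $\es<d_0$ satisfies $\es=e$. All but finitely many of the tori in the proof of Theorem \ref{B} satisfy $\es<\min\{e,d_0\}$, and so do their small deformations. \qed

\section{Questions and outlook}\label{s:q}

Our construction spends three complex dimensions on the cone, and a fourth on removing double points.

\begin{question}
Does $\C^3$ contain a stably exotic torus?
\end{question}

In dimension six, Brendel's theorem remains the best local result we know. For dimension four, see \cite{BHS}.

A monotone torus has no Maslov zero class of positive area, so the mechanism of this paper is not available for it.

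\begin{question}
Is there a monotone stably exotic torus in some $\C^n$?
\end{question}

When $\Gamma(a)$ is non-zero and discrete, only finitely many values of $b_1$ are available in a given chart. This is why Theorem \ref{C} is weaker than Theorem \ref{B} for such classes.

\begin{question}
In such an area class, does a Darboux ball contain infinitely many pairwise stably distinct exotic tori?
\end{question}

\end{document}
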